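\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\matR}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\rc}{\mathrm{rc}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\td}{trdeg}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A converse to the Tarski--Seidenberg theorem]
{A converse to the Tarski--Seidenberg theorem for o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that an o-minimal expansion of a real closed field admits
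quantifier elimination in a language of bounded arity only if all
its definable sets are semialgebraic. In particular, no finite
supply of definable functions and relations eliminates quantifiers
in the real exponential field, or in any non-semialgebraic
quasianalytic structure. We show, moreover, that the number of
existential quantifiers cannot be bounded, by constructing for
every $r$ a set which needs exactly $r$ of them. The proof combines
an inequality of Ax--Schanuel type, valid in every o-minimal field,
with a deformation theorem for quantifier-free formulas.
\end{abstract}

\maketitle

\section{Introduction}

By the Tarski--Seidenberg theorem, the real field eliminates
quantifiers in the finite language of ordered rings. The classical
extensions of this theorem all use functions in arbitrarily many
variables. J.~Denef and L.~van den Dries~\cite{DD} use all
restricted analytic functions together with $1/x$, and for
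$\matR_{an,\exp}$ one adds $\exp$ and $\log$~\cite{DMM}. For
quasianalytic structures~\cite{RSW}, one uses a whole quasianalytic
system together with $1/x$ and the roots (K.J.~Nowak~\cite{Now2},
J.-P.~Rolin and T.~Servi~\cite{RS}).

Several smaller languages are known to be insufficient. Building on
Osgood's example~\cite{Os}, van den Dries~\cite{D1} excluded
languages of total analytic functions that are not all
semialgebraic. A.~Macintyre and D.~Marker~\cite{MM} showed that
$\log$ is needed in $\matR_{an,\exp}$, and Nowak~\cite{Now1} that
the roots may be needed in a quasianalytic structure.
A.~Gabrielov~\cite{Ga} proved that elimination fails for
exponential algebraic functions, even with division. These results
leave open whether a better choice of language would succeed. One
might hope, for instance, to eliminate quantifiers in
$\matR_{\exp}$ by naming $\log$, Lambert's function and finitely
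many other implicit functions. We show that this is impossible, not
only in $\matR_{\exp}$, but in every o-minimal field that is not
semialgebraic.

\vspace{1ex}

Throughout, $R$ is an o-minimal expansion of a real closed field.
Unless stated otherwise, \emph{definable} means definable with
parameters from $R$. For $k\geq1$, let $\cL_k$ be the language
consisting of $<$, of all semialgebraic functions $R^n\to R$,
$n\geq0$, and of all definable functions $R^l\to R$ with $l\leq k$.
By cell decomposition, every definable subset of $R^{k+1}$ is given
by a quantifier-free $\cL_k$-formula. Thus any language of
definable functions and relations of arity $\leq k$ can be
translated into $\cL_k$ without adding quantifiers.
Following~\cite{DDF}, the \emph{existential rank} of a set in
$\cL_k$ is the least $r$ such that the set is defined by a formula
$\exists w_1\ldots\exists w_r\,\varphi$, where $\varphi$ is a
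quantifier-free $\cL_k$-formula. It is $\infty$ if there is no such
$r$.

\begin{theorem}\label{main}
Suppose that some definable set is not semialgebraic. Then there is
a $k_0$ such that, for all $k\geq k_0$ and $r\geq1$, some definable
set has existential rank exactly $r$ in $\cL_k$. If some definable
function of one variable is not semialgebraic, one can take
$k_0=1$.

Consequently, $R$ admits quantifier elimination in a language of
bounded arity if and only if all its definable sets are
semialgebraic.
\end{theorem}

No analyticity, smoothness or growth assumption is made on $R$. By
Wilkie's theorem~\cite{Wi}, every set definable in $\matR_{\exp}$
is existentially definable. Theorem~\ref{main} shows that the
number of unknowns in such definitions is unbounded, and stays so
after finitely many definable functions are named. In contrast,
nine unknowns suffice for all diophantine sets of natural numbers
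(Matiyasevich; see~\cite{Jo}).

For $\matR_{an}$, the last assertion of the theorem already follows
from S.~Randriambololona's result~\cite{Ra} that this structure is
not generated by functions in a bounded number of variables. Such
an argument cannot apply to $\matR_{\exp}$, which is generated by
one unary function.

\vspace{1ex}

The sets in question are explicit. Call definable functions
$f_1,\ldots,f_q:R\to R$ \emph{algebraically independent} if no
non-zero polynomial over $R$ vanishes on the image of
$f=(f_1,\ldots,f_q)$.

\begin{theorem}\label{explicit}
Let $k,r\geq1$.

1) If the $2k+4$ definable functions
$f_0,\ldots,f_{k+1},g_0,\ldots,g_{k+1}$ are algebraically
independent, then the set of all $(a,y_1,y_2)\in R^{k+1}\times R^2$
such that
$$ \exists t\ \Big(\, y_1=f_0(t)+\sum_{j=1}^{k+1}a_jf_j(t)\ \wedge\
   y_2=g_0(t)+\sum_{j=1}^{k+1}a_jg_j(t)\Big) $$
is not defined by any quantifier-free $\cL_k$-formula.

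2) If $q>(r+1)(k+2)$ and the definable functions $f_1,\ldots,f_q$
are algebraically independent, then the set of all
$(p^0,\ldots,p^r,y)\in(R^q)^{r+1}\times R$ such that
$$ \exists t_0\ldots\exists t_r\ \Big(\, y=t_0+\ldots+t_r\ \wedge\
   \bigwedge_{i=0}^{r}\ p^i\cdot f(t_i)=1\Big) $$
has existential rank exactly $r$ in $\cL_k$.
\end{theorem}

\begin{example}
The functions $\exp(t),\exp(t^2),\exp(t^3),\ldots$, restricted to
$[0,1]$ and extended by zero, are algebraically independent.
Theorem~\ref{explicit} applies to them in any o-minimal expansion
of the real field in which they are definable, however large.
\end{example}

There are two ingredients. Section~2 bounds the algebraic
dependence between a field generated by terms and a definably
closed field. Section~3 shows that an existential definition of a
hypersurface forces its slopes into a field generated by terms. The
two theorems above are deduced in Section~4.

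\vspace{1ex}

We now fix the setting (cf.~\cite{D2,FK}). We work in an elementary
extension $E$ of $R$. For $X\subset E$, write $R\gen X$ for the
definable closure of $R\cup X$; the fields of this form are called
\emph{closed}, and are elementary substructures of $E$. The words
\emph{independent} and \emph{basis}, when unqualified, and the
symbol $\rk$ refer to the pregeometry $X\mapsto R\gen X$. We always
assume that $n=\rk E$ is finite. The real closure of a subfield $F$
in $E$ is denoted by $F^{\rc}$. The following facts are standard.

\begin{enumerate}
\item[(F1)] Let $c$ be an independent tuple. Every definable set
containing $c$ is a neighbourhood of $c$. For every $\ell$, every
definable function is of class $C^\ell$ near $c$.
\item[(F2)] Let $p$ be a basis of $E$. The formula
$\nabla h(p):=(\partial_1h(p),\ldots,\partial_nh(p))$, for
definable $h$, gives an $R$-derivation $\nabla:E\to E^n$. It
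satisfies $\nabla g(c)=\sum_i\partial_ig(c)\nabla c_i$ for
definable $g$ and independent $c$.
\item[(F3)] For $X\subset E$, the $E$-span of $\nabla X$ has
dimension $\rk X$. Hence $a\in R\gen X$ if and only if $\nabla a$
lies in this span.
\end{enumerate}
Here (F3) follows from (F2), applied to a change of basis.

Let $m\in E^N$. A \emph{$k$-tower over $m$} is a chain of fields
$K_0\subset\ldots\subset K_s$, given together with independent
tuples $c^j$ of at most $k$ elements of $K_j$, such that
$$ K_0=R(m)^{\rc},\qquad K_{j+1}=\big(K_j\cdot R\gen{c^j}\big)^{\rc}
   \quad (j<s). $$
Its \emph{top} is $K_s$, and its \emph{excess} is $e:=N-\rk m$.
Note that $K_s\subset R\gen m$. We omit $k$ when it plays no role.
Every closed field is the top of a tower of excess $0$ over any of
its bases.

\section{An Ax--Schanuel inequality for o-minimal fields}

In this section we establish the following estimate. Its essential
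feature is that the bound does not depend on the length of the
tower.

\begin{theorem}\label{AS}
Let $K$ be the top of a tower of excess $e$, let $D$ be a closed
field and $B:=K\cap D$. Then, for every field $F$ with
$B\subset F\subset D$ and every finite tuple $z$ in $D$,
$$ \td(z/F)-\td(z/KF)\ \leq\ e+\rk(D/B)-\rk(D/K). $$
\end{theorem}

\begin{remark}
The use of Lie derivatives of K\"ahler differentials comes from
J.~Ax~\cite{Ax}. His theorem and its generalizations (see
e.g.~\cite{BCFN}) concern solutions of particular algebraic
differential equations, whereas the functions here need not satisfy
any. Lemma~\ref{descent} below is classical. Lemma~\ref{two} is
close to M.~Rovinsky's theorem~\cite{Ro} that the automorphisms over
two algebraically closed subfields generate a dense subgroup of the
group over their intersection. We give direct proofs of both.
\end{remark}

Let $\Omega:=\Omega_{E/R}$ be the space of K\"ahler differentials.
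For a field $F$ between $R$ and $E$, let $\Omega_F$ be the $F$-span
of $\dd F$ in $\Omega$. We write $EX$ for the $E$-span of a set of
vectors $X$. As the characteristic is zero, elements of $E$ are
algebraically independent over $F$ if and only if their
differentials are linearly independent modulo $E\Omega_F$. An
$E$-subspace $W\subset\Omega$ is \emph{$F$-rational} if it is
spanned by $W\cap\Omega_F$. An $R$-derivation $\delta$ of $E$
determines a linear form on $\Omega$, with
$\dd b\mapsto\delta b$, and the additive operator
$$ \Lie_\delta:\Omega\longrightarrow\Omega,\qquad
   \Lie_\delta(a\,\dd b)=\delta a\,\dd b+a\,\dd(\delta b). $$

For an independent tuple $c$ and a definable function $g$, put
$$ \omega_{g,c}:=\dd g(c)-\sum_i\partial_ig(c)\,\dd c_i. $$
Given a tower over $m\in E^N$ with top $K$, let $A\subset\Omega_K$
be the $K$-span of all the forms $\omega_{g,c^j}$, where $c^j$ runs
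over the tuples of the tower. Induction on the length gives
\begin{equation}\label{span}
  \Omega_K=A+K\,\dd m_1+\ldots+K\,\dd m_N .
\end{equation}
The $E$-linear map $\Omega\to E^n$ induced by $\nabla$ vanishes on
$A$, by (F2).

\begin{lemma}\label{descent}
Let $\Delta$ be a set of $R$-derivations of $E$ whose common field
of constants is $F$. If an $E$-subspace $W\subset E\Omega_F$ is
stable under $\Lie_\delta$ for all $\delta\in\Delta$, then $W$ is
$F$-rational.
\end{lemma}

\begin{proof}
The differentials of a transcendence basis of $F/R$ form a basis of
$E\Omega_F$, in which $\Lie_\delta$ acts by applying $\delta$ to
the coordinates. The space $W$ is spanned by its non-zero vectors
$\omega$ of minimal support, normalized so that one coordinate is
$1$. For these, $\Lie_\delta\omega\in W$ has smaller support, and
hence vanishes. So the coordinates of $\omega$ lie in $F$.
\end{proof}

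\begin{lemma}\label{two}
Let $K,D$ be real closed fields between $R$ and $E$, and
$B:=K\cap D$. If $W\subset\Omega$ is both $K$-rational and
$D$-rational, then $W\subset E\Omega_B$.
\end{lemma}

\begin{proof}
Let $U\supset E$ be an algebraically closed field of cardinality
greater than that of $E$, and regard $U\otimes_E\Omega$ as a
subspace of $\Omega_{U/R}$. The fields $\bar K=K(\sqrt{-1})$ and
$\bar D=D(\sqrt{-1})$ are algebraically closed, and their
intersection is $\bar B=B(\sqrt{-1})$. The group $G$ generated by
$\Aut(U/\bar K)$ and $\Aut(U/\bar D)$ acts semilinearly on
$\Omega_{U/R}$. It preserves $U\Omega_B$ and, by hypothesis, $UW$.

Let $\omega\in W$, and choose a finite tuple $a$ with
$\omega\in\Omega_{R(a)}$. Take $\sigma\in G$ for which
$$ t:=\max\{\td(\sigma a/\bar K),\ \td(\sigma a/\bar D)\} $$
is as large as possible. By symmetry, assume that
$t=\td(\sigma a/\bar K)$. Composing $\sigma$ with an element of
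$\Aut(U/\bar K)$, we may also assume that $b:=\sigma a$ satisfies
$\td(b/\bar K\bar D)=t$. Then $\td(b/\bar D)=t$, by maximality.

The algebraic loci of $b$ over $\bar K$ and over $\bar D$ are thus
absolutely irreducible varieties of dimension $t$. Their
intersection is defined over $\bar K\bar D$ and contains $b$, so it
has dimension $t$ as well. Hence the two loci coincide, and their
smallest field of definition lies in $\bar B$. Therefore
$\td(b/\bar B)=\td(b/\bar K)$, which means that
$$ U\Omega_{B(b)}\cap U\Omega_K=U\Omega_B . $$
The form $\sigma\omega$ belongs to $U\Omega_{B(b)}$ and to
$UW\subset U\Omega_K$, hence to $U\Omega_B$. Applying
$\sigma^{-1}$, we get $\omega\in U\Omega_B\cap\Omega=E\Omega_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{AS}]
Put
$$ V:=E\Omega_K\cap E\Omega_D,\qquad W:=EA\cap E\Omega_D . $$

We first show that $W$ is $D$-rational. For $v\in E^n$, consider
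the derivation $\delta=v\cdot\nabla$. From (F2) and the symmetry of
second derivatives we obtain
$$ \Lie_\delta\,\omega_{g,c}
   =\sum_i\delta c_i\;\dd\big(\partial_ig(c)\big)
    -\sum_{i,j}\partial_i\partial_jg(c)\,\delta c_i\;\dd c_j
   =\sum_i\delta c_i\;\omega_{\partial_ig,c}. $$
Thus $\Lie_\delta$ preserves $EA$. If $v$ is orthogonal to
$\nabla D$, it also preserves $E\Omega_D$, and hence $W$. By (F3),
the common field of constants of these latter derivations is $D$.
So Lemma~\ref{descent} applies.

Next, we show that $W$ is $K$-rational. Let $\delta$ be an
arbitrary $K$-derivation of the field $E$; it need not respect
definable functions. Since $\Lie_\delta$ kills $\Omega_K$, it
preserves $EA$. Take $\omega=\sum_ja_j\,\dd b_j\in W$ with
$a_j,b_j\in D$. As $\omega\in E\Omega_K$, we have
$\sum_ja_j\,\delta b_j=0$. Subtracting the differential of this
identity from $\Lie_\delta\omega$, we find
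$$ \Lie_\delta\omega=\sum_j(\delta a_j\,\dd b_j-\delta b_j\,\dd a_j)
   \in E\Omega_D . $$
Hence $\Lie_\delta\omega\in W$. Such forms $\omega$ span $W$, so
$\Lie_\delta$ preserves $W$. Since $K$ is algebraically closed in
$E$, it is the common field of constants of the $K$-derivations,
and Lemma~\ref{descent} applies again.

Lemma~\ref{two} now gives $W\subset E\Omega_B\subset V$, and it
remains to count dimensions. The space $V/W$ embeds in
$E\Omega_K/EA$, which has dimension $\leq N$ by \eqref{span}. The
latter space is mapped by $\nabla$ onto $E\nabla K$, of dimension
$\rk m$, so with a kernel of dimension $\leq e$. The image of $V$
lies in $E\nabla K\cap E\nabla D$, which has dimension
$\rk D-\rk(D/K)$. On the other hand, $E\Omega_B/W$ is mapped onto
$E\nabla B$. Consequently,
$$ \dim V/E\Omega_B\ \leq\ e+\rk D-\rk(D/K)-\rk B . $$
Finally, $\td(z/F)-\td(z/KF)$ is the dimension of the kernel of
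$$ E\Omega_{F(z)}/E\Omega_F\longrightarrow
   \Omega/(E\Omega_K+E\Omega_F). $$
Since $F(z)\subset D$, this kernel is contained in
$(V+E\Omega_F)/E\Omega_F$, which is a quotient of $V/E\Omega_B$.
\end{proof}

The simplest case is the following familiar fact.

\begin{corollary}\label{indep}
Let $C$ be a closed field and $x\in E\setminus C$. A tuple in
$R\gen x$ that is algebraically independent over $R$ remains so
over $C$.
\end{corollary}

\begin{proof}
Take $K=C$, $D=R\gen x$ and $F=R$. By the exchange property, $B=R$,
and the bound is $0$.
\end{proof}

We shall apply the theorem to a single step of a tower, as follows.
For $m\in E^N$, define the linear map
\begin{equation}\label{pi}
  \pi:E^N\longrightarrow E^n,\qquad \pi(u):=\sum_iu_i\nabla m_i .
\end{equation}

\begin{corollary}\label{step}
Let $K\subset K'$ be consecutive fields in a $k$-tower of excess
$e$ over $m\in E^N$. Let $x\in E$, and let $z\in R\gen x^q$ be
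algebraically independent over $R$. If
$$ \td(z/K')<q-e-1, $$
then $\nabla x\in\pi(EV)$ for some $K$-subspace $V\subset K^N$ of
dimension $\leq k+1$.
\end{corollary}

\begin{proof}
Write $K'=(K\cdot R\gen c)^{\rc}$, and put $D:=R\gen{c,x}$,
$B:=K\cap D$ and $F:=R\gen B$. The tuple $c$ lies in $B$, so
$\rk(D/B)\leq1$ and $K'\subset(KF)^{\rc}$. If $x\notin F$, then
$\td(z/F)=q$ by Corollary~\ref{indep}, and Theorem~\ref{AS} yields
$\td(z/KF)\geq q-e-1$, contrary to the hypothesis. Hence $x\in F$.

As $\rk B\leq k+1$, the vector $\nabla x$ is an $E$-linear
combination of at most $k+1$ vectors $\nabla b$ with $b\in K$. By
\eqref{span}, each of these belongs to $\pi(K^N)$.
\end{proof}

\section{Deformation of quantifier-free formulas}

The forms in $A$ express the first-order constraints which
functions of $k$ variables impose on a motion of the point $m$. We
now show that these are the only constraints that a quantifier-free
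formula can detect.

A function germ at a point of $E^N$ is called \emph{smooth} if it
is definable with parameters from $E$ and, for every $\ell$, is of
class $C^\ell$ on some neighbourhood, which may depend on $\ell$. A
\emph{manifold germ} $M$ is, up to a permutation of coordinates,
the graph of a smooth map germ, and $\cO(M)$ is its ring of smooth
function germs. The inverse function, implicit function and
constant rank theorems hold for such germs, with the usual proofs
(cf.~\cite[Chap.~7]{D2}).

\begin{theorem}\label{deform}
Suppose that $m\in E^N$ satisfies a quantifier-free $\cL_k$-formula
$\varphi$. Then there exist a $k$-tower over $m$, with top $K$, and
a manifold germ $M\subset E^N$ at $m$ such that

1) $\varphi$ holds on $M$;

2) $(\delta m_1,\ldots,\delta m_N)\in T_mM$ for every
$R$-derivation $\delta:K\to K$ that annihilates $A$.
\end{theorem}

\begin{remark}
In an analytic or quasianalytic structure, a function germ is
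determined by its Taylor series. A general o-minimal structure may
define flat functions, and need not admit $C^\infty$ cell
decomposition~\cite{LR}. Our substitute for quasianalyticity is to
embed the whole \emph{field} $K$ into $\cO(M)$. Every germ that
occurs is then either zero or a unit.
\end{remark}

We need some notation. Let $c$ be a maximal independent subtuple of
$m$, and write $m=h(c)$ with $h$ definable. The image of the germ
of $h$ at $c$ is a manifold germ $S_m$ at $m$. By (F1), it is
contained in every definable set containing $m$. Therefore each
element $\kappa=g(m)$ of $R\gen m$ determines a germ
$\kappa^\natural:=g|_{S_m}\in\cO(S_m)$, and the map
$\kappa\mapsto\kappa^\natural$ commutes with definable functions.
If $b$ is an independent tuple in $R\gen m$, then $b^\natural$ is a
submersion, by (F2) and (F3).

Let $K$ be a field with $R(m)\subset K\subset R\gen m$, and let
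$A\subset\Omega_K$ be any $K$-subspace satisfying \eqref{span}. A
\emph{realization} of $(K,A)$ at $m$ consists of a manifold germ
$M\supset S_m$ at $m$ and an $R$-algebra homomorphism
$\Theta:K\to\cO(M)$ such that
\begin{enumerate}
\item[(R1)] $\Theta m_1,\ldots,\Theta m_N$ are the coordinate
functions, and $\Theta\kappa|_{S_m}=\kappa^\natural$ for all
$\kappa$; in particular, $(\Theta\kappa)(m)=\kappa$;
\item[(R2)] $\Theta^*A=0$, where $\Theta^*(a\,\dd b)$ is the germ
of the $1$-form $\Theta a\cdot\dd(\Theta b)$ on $M$;
\item[(R3)] $\dim M=\dim_K\Omega_K/A$.
\end{enumerate}
For a polynomial $P$ over $K$, let $P^\Theta$ be the result of
applying $\Theta$ to its coefficients.

A homomorphism satisfying (R1), defined on a ring between $R[m]$
and $R\gen m$, extends uniquely to the real closure of the fraction
field so that (R1) still holds. Indeed, non-zero elements are sent
to units. An algebraic element $\alpha$ with minimal polynomial $P$
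is sent to the unique smooth root of $P^\Theta$ whose value at $m$
is $\alpha$. The same uniqueness on $S_m$ shows that this root
restricts to $\alpha^\natural$.

\begin{lemma}\label{adjoin}
Let $(M,\Theta)$ be a realization of $(K,A)$ at $m$.

1) The map $\Theta^*$ induces an isomorphism
$E\Omega_K/EA\to T_m^*M$. For every finite tuple $b$ in $K$, the
map germ $\Theta b$ has constant rank.

2) Let $\gamma\in E^l$, $L:=K(\gamma)$, and let $\mathfrak p$ be
the ideal of $\gamma$ in $K[T_1,\ldots,T_l]$. The equations
$P^\Theta(\xi,\eta)=0$, $P\in\mathfrak p$, define a manifold germ
$J\subset M\times E^l$ at $(m,\gamma)$. Extending $\Theta$ by
$\gamma_i\mapsto\eta_i$, one obtains a realization of $(L,LA)$ at
$(m,\gamma)$ on $J$.
\end{lemma}

\begin{proof}
1) Take a basis of $\Omega_K/A$. Its image under $\Theta^*$
consists of $\dim M$ forms, and the differentials of the
coordinates are $\cO(M)$-linear combinations of them. So these
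forms are a coframe of $M$, which gives the first assertion. In
this coframe, the Jacobian matrix of $\Theta b$ is the image under
$\Theta$ of a matrix over $K$. Each of its minors is therefore zero
or a unit.

2) Let $t:=\td(L/K)$. By the Jacobian criterion, the localization
of $\mathfrak p$ at $\mathfrak p$ is generated by polynomials
$P_1,\ldots,P_{l-t}\in\mathfrak p$ whose gradients at $\gamma$ are
linearly independent. The equations $P_i^\Theta=0$ define a
manifold germ of dimension $\dim M+t$. If $Q\notin\mathfrak p$,
then $Q^\Theta(m,\gamma)=Q(\gamma)\neq0$. Hence every $P^\Theta$,
$P\in\mathfrak p$, vanishes on this germ, and $\Theta$ extends to
$L$. Applying $\natural$ to the relations $P(\gamma)=0$, we see
that $S_{(m,\gamma)}\subset J$. Conditions (R1) and (R2) are now
clear, and (R3) holds because $\dim_L\Omega_L/L\Omega_K=t$.
\end{proof}

\begin{lemma}\label{realize}
Let $K$ be the top of a tower over $m$, and $A$ its space of forms.
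Then $(K,A)$ has a realization at $m$ such that
\begin{equation}\label{commute}
  \Theta\big(g(c)\big)=g\circ\Theta c
\end{equation}
for every tuple $c=c^j$ of the tower and every definable function
$g$.
\end{lemma}

\begin{proof}
Start from the field $R$, the empty tuple and a one-point manifold,
and adjoin $\gamma=m$ by Lemma~\ref{adjoin}. Passing to the real
closure, we get a realization of $(K_0,0)$.

Suppose now that $(M,\Theta)$ has been constructed for $(K,A)$, and
let $(K',A')$ be obtained by one more step, with tuple $c$. Put
$C:=R\gen c$. For a finite tuple $\gamma=g(c)$ in $C$, where
$g=(g_1,\ldots,g_l)$, let $L$ and $J$ be as in Lemma~\ref{adjoin}.
By both parts of that lemma, the map
$$ \Phi:J\ni(\xi,\eta)\longmapsto(\Theta c(\xi),\eta) $$
has constant rank. It is thus a submersion onto a manifold germ $Z$
at $(c,\gamma)$.

Let $\Gamma$ be the germ of the graph of $g$ at $(c,\gamma)$. Since
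$c^\natural$ is a submersion and
$\gamma^\natural=g\circ c^\natural$, the map $\Phi$ sends
$S_{(m,\gamma)}$ submersively onto $\Gamma$. Hence
$\Gamma\subset Z$. It follows that $\Phi^{-1}(\Gamma)$ is a
manifold germ. Its conormal space in
$T^*_{(m,\gamma)}J\simeq E\Omega_L/EA$ is spanned by the forms
$\omega_{g_i,c}$. Further, $\Phi^{-1}(\Gamma)$ is the graph of
$g\circ\Theta c$ over
$$ M_\gamma:=\{\xi\in M:\ (\xi,g(\Theta c(\xi)))\in J\}. $$
So $M_\gamma$ is a manifold germ containing $S_m$, and its
dimension is that of
$$ Q_\gamma:=E\Omega_{K(\gamma)}\Big/\Big(EA+\sum_iE\,\omega_{g_i,c}\Big). $$

When the tuple $\gamma$ is enlarged, the germ $M_\gamma$ can only
decrease. Choose $\gamma$ for which its dimension is least, and put
$M':=M_\gamma$. Then $M_{\gamma'}=M'$ for every larger tuple
$\gamma'$. Each space $Q_{\gamma'}$ is spanned by the $\dd m_i$, so
the natural maps $Q_\gamma\to Q_{\gamma'}$ are surjective, and
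hence bijective. The direct limit of these spaces is
$E\Omega_{K'}/EA'$. Therefore $\dim M'=\dim_{K'}\Omega_{K'}/A'$.

A polynomial relation over $K$ among elements of $C$ involves only
a finite tuple $\gamma'$, and the corresponding equation holds on
$M_{\gamma'}$. Consequently,
$$ \kappa\longmapsto\Theta\kappa|_{M'},\qquad
   g(c)\longmapsto g\circ\Theta c\,|_{M'} $$
define a homomorphism $K[C]\to\cO(M')$. It satisfies (R1), and
so extends to $K'$. The identities \eqref{commute} hold by
construction, and they imply (R2) by the chain rule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{deform}]
List the subterms of $\varphi$, each after its own subterms. We
build the tower along this list, so that the value at $m$ of each
subterm belongs to the field constructed so far. Consider a subterm
$G(\tau_1,\ldots,\tau_l)$, and put
$b:=(\tau_1(m),\ldots,\tau_l(m))$. If $G$ is semialgebraic, then
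$G(b)\in R(b)^{\rc}$ and no step is needed; let $c$ be a maximal
subtuple of $b$ that is algebraically independent over $R$.
Otherwise $l\leq k$; let $c$ be a maximal independent subtuple of
$b$, and add a step with the tuple $c$.

Let $(M,\Theta)$ be given by Lemma~\ref{realize} for the resulting
tower. In the second case, \eqref{commute} holds for $c$ and all
definable $g$. In the first case, it holds for $c$ and all
semialgebraic $g$. Indeed, let $P$ be the minimal polynomial of
$g(c)$ over $R(c)$. By (F1) for the pure field, both sides are
smooth roots of $P^\Theta$, and they have the same value at $m$.

Write $b=h(c)$, with $h$ semialgebraic in the first case and
definable in the second. Applying \eqref{commute} to the components
of $h$ and to $G\circ h$, we get
$$ \Theta\big(G(b)\big)=G\circ h\circ\Theta c=G\circ\Theta b . $$
By induction, $\tau|_M=\Theta(\tau(m))$ for every subterm $\tau$.
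Each germ $\Theta\kappa$ has constant sign, equal to that of
$\kappa$. So the atomic subformulas of $\varphi$ keep their truth
values on $M$, which proves 1).

A derivation $\delta$ as in 2) gives a linear form on
$E\Omega_K/EA\simeq T^*_mM$. This is a tangent vector, and its
coordinates are the $\delta m_i$.
\end{proof}

\begin{corollary}\label{slopes}
Let $Y\subset R^{n+1}$ be a definable set with empty interior and
of existential rank $\leq r$ in $\cL_k$, where $r\geq0$. Suppose
that $(p,y)\in Y(E)$, where $p$ is a basis of $E$, and compute
$\nabla$ in this basis. Then, for some $w\in E^r$, there is a
$k$-tower over $(p,y,w)$ whose top contains all the coordinates of
$\nabla y$. The excess of this tower is $r+1$.
\end{corollary}

\begin{proof}
Let $\exists w_1\ldots\exists w_r\,\varphi$ define $Y$. Choose a
witness $w\in E^r$, and apply Theorem~\ref{deform} to $m=(p,y,w)$.
Write $y=h(p)$ with $h$ definable. By cell decomposition and (F1),
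the set $Y$ coincides near $(p,y)$ with the graph of $h$. Hence $M$
projects into this graph.

The vectors $\nabla p_i$ are linearly independent, so the forms
$\dd p_i$ are linearly independent modulo $A$. Thus there are
$R$-derivations $\delta_j:K\to K$, annihilating $A$, with
$\delta_jp_j=1$ and $\delta_jp_i=0$ for $i\neq j$. Since
$\delta_jm$ is tangent to $M$, we conclude that
$\partial_jh(p)=\delta_jy\in K$.
\end{proof}

\section{Construction of the counterexamples}

We begin with the explicit sets. Observe that, by compactness,
algebraically independent functions take values that are
algebraically independent over $R$ at some point $x$ of an
elementary extension. Then $x\notin R$ and, by (F3), the
derivatives of these functions do not vanish at $x$.

\begin{proof}[Proof of Theorem~\ref{explicit}, part 1)]
Denote the set by $Y$. It is a definable image of $R^{k+2}$, so its
interior is empty. Choose $x$ such that
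$$ z:=\big(f_0(x),\ldots,f_{k+1}(x),g_0(x),\ldots,g_{k+1}(x)\big) $$
is algebraically independent over $R$, and then
$a=(a_1,\ldots,a_{k+1})$ such that $(x,a)$ is independent. Put
$E:=R\gen{x,a}$. Let $m=(a,y_1,y_2)$ be the point of $Y(E)$ given
by $t=x$. Consider in $E^{k+3}$ the vectors
$$ v:=(-f_1(x),\ldots,-f_{k+1}(x),1,0),\quad
   v':=(-g_1(x),\ldots,-g_{k+1}(x),0,1). $$
With $\pi$ as in \eqref{pi}, we have $\pi(v')\in E\nabla x$ and
$$ \pi(v)=\Big(f_0'(x)+\sum_ja_jf_j'(x)\Big)\nabla x . $$
The last coefficient is non-zero, because $f_0'(x)\neq0$ and $a$ is
algebraically independent over $R\gen x$. By (F3), the tuple
$p:=(a,y_1)$ is a basis of $E$; from now on we compute $\nabla$ in
this basis. The map $\pi$ is surjective with one-dimensional
kernel, so
$$ P:=Ev+Ev'=\pi^{-1}(E\nabla x). $$

Let $K\supset R(m)$ be a subfield of $E$ with $\td(z/K)\geq2k+2$.
We claim that
\begin{equation}\label{transversal}
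  P\cap EV=0\quad\text{for every subspace } V\subset K^{k+3}
  \text{ with } \dim V\leq k+1 .
\end{equation}
Indeed, $f_0(x)$ and $g_0(x)$ lie in the field generated over $K$
by the other $2k+2$ coordinates of $z$, so those are algebraically
independent over $K$. Thus $P$ is a generic point over $K$ of the
Grassmannian of planes. The planes meeting $EV$ trivially form a
non-empty Zariski open set defined over $K$, whence the claim.

Suppose that $Y$ is quantifier-free in $\cL_k$.
Corollary~\ref{slopes} gives a $k$-tower
$K_0\subset\ldots\subset K_s$ over $m$, of excess $1$, with
$\nabla y_2\in K_s^{k+2}$. We show that $\td(z/K_j)\geq2k+2$ for
all $j$. For $j=0$, this follows from $\td(z,a/R)=3k+5$ and
$\td(K_0/R)\leq k+3$. If it held for $j$ but not for $j+1$, then
Corollary~\ref{step}, with $q=2k+4$, would give a subspace
$V\subset K_j^{k+3}$ of dimension $\leq k+1$ and a vector $u\in EV$
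with $\pi(u)=\nabla x$. Then $0\neq u\in P\cap EV$, contrary to
\eqref{transversal}.

Hence \eqref{transversal} holds for $K_s$. But $(\nabla y_2,-1)$ is
a non-zero vector of $K_s^{k+3}$ lying in $\ker\pi\subset P$. This
contradiction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}, part 2)]
Denote the set by $Y$, and put $n:=(r+1)q$. Substituting
$t_0=y-t_1-\ldots-t_r$, we see that its existential rank is at most
$r$. For fixed $t_i$, the vector $p^i$ is confined to a hyperplane.
So $\dim Y\leq n$, and $Y$ has empty interior in $R^{n+1}$.

Choose independent elements $x_0,\ldots,x_r$ such that each tuple
$z^i:=f(x_i)$ is algebraically independent over $R$. Choose
elements $p^i_l$, $0\leq i\leq r$, $2\leq l\leq q$, independent
over the $x_i$. Let $E$ be the closed field, of rank $n$, generated
by all these elements. Define $p^i_1$ by $p^i\cdot z^i=1$, and put
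$y:=x_0+\ldots+x_r$. Differentiation gives
\begin{equation}\label{grad}
  \lambda_i\nabla x_i=-\sum_lz^i_l\,\nabla p^i_l,\qquad
  \lambda_i:=p^i\cdot f'(x_i).
\end{equation}
After elimination of $p^i_1$, the element $\lambda_i$ is an affine
expression in $p^i_2,\ldots,p^i_q$ over $R\gen{x_i}$, with constant
term $f_1'(x_i)/f_1(x_i)\neq0$. Hence $\lambda_i\neq0$, and
$p=(p^0,\ldots,p^r)$ is a basis of $E$ by (F3). We compute $\nabla$
in this basis. By \eqref{grad}, the $i$-th block of coordinates of
$\nabla x_i$ is $-z^i/\lambda_i$, and its other blocks vanish.

Suppose that $Y$ has existential rank $\leq r-1$.
Corollary~\ref{slopes} gives a $k$-tower
$K_0\subset\ldots\subset K_s$ of excess $r$, over a tuple
$m=(p,y,w)\in E^{n+r}$, such that $\nabla y\in K_s^n$. Thus
$z^i/\lambda_i\in K_s^q$. Since $p^i\cdot z^i=1$, it follows that
$z^i\in K_s^q$ for every $i$.

On the other hand, $x_i$ together with the $n-1$ coordinates of $p$
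other than $p^i_1$ is a basis of $E$. Hence
$\td(z^i,p/R)\geq q+n-1$, and
$$ \td(z^i/K_0)\ \geq\ (q+n-1)-(n+r)\ =\ q-r-1\ >\ 0 . $$
Let $s_i<s$ be the last index for which
\begin{equation}\label{large}
  \td(z^i/K_{s_i})\geq q-r-1 .
\end{equation}
By Corollary~\ref{step}, there are a subspace
$V_i\subset K_{s_i}^{n+r}$ of dimension $\leq k+1$ and a vector
$u_i\in EV_i$ with $\pi(u_i)=\nabla x_i$.

The vector $v_i:=(\nabla x_i,0)\in E^n\times E^r$ also satisfies
$\pi(v_i)=\nabla x_i$. The $r+1$ vectors $u_i-v_i$ thus lie in
$\ker\pi$, which has dimension $r$. So there is a non-trivial
relation
$$ \sum_i\mu_iv_i=\sum_i\mu_iu_i,\qquad \mu_i\in E . $$
Among the indices with $\mu_j\neq0$, take one for which $s_j$ is
largest. The right-hand side is then an $E$-linear combination of
at most $(r+1)(k+1)$ vectors with coordinates in $K_{s_j}$. The
$j$-th block of the left-hand side is a non-zero multiple of $z^j$.
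Hence $z^j$ lies in a linear subspace of dimension
$\leq(r+1)(k+1)$ defined over $K_{s_j}$. Together with
\eqref{large}, this yields
$$ q-r-1\leq(r+1)(k+1), $$
contrary to the assumption $q>(r+1)(k+2)$.
\end{proof}

\vspace{1ex}

To pass to an arbitrary structure, we must produce many
algebraically independent functions from a single transcendental
one. This is another application of Theorem~\ref{AS}.

\begin{lemma}\label{many}
Let $h:R\to R$ be a definable function such that $h(u)$ is
transcendental over $R(u)$ for some $u$ in an elementary extension.
Then, for every $q$, there are an elementary extension $R'$ of $R$
and $a_1,b_1,\ldots,a_q,b_q\in R'$ such that the functions
$h(a_i+b_it)$, $i=1,\ldots,q$, are algebraically independent in
$R'$.
\end{lemma}

\begin{proof}
Clearly, $u\notin R$. Choose an independent tuple
$(x,u_1,b_1,\ldots,u_q,b_q)$ in which every $u_i$ has the same type
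over $R$ as $u$. Put $a_i:=u_i-b_ix$ and
$R_i:=R\gen{a_1,b_1,\ldots,a_i,b_i}$, with $R_0=R$. We prove by
induction that $h(u_1),\ldots,h(u_i)$ are algebraically independent
over $R_i$. The lemma then follows with $R'=R_q$.

Take $R_{i-1}$ as the ground structure, and $E:=R_i\gen x$ with the
basis $(a_i,b_i,x)$. Consider the closed fields
$$ K:=R_i,\qquad D:=R_{i-1}\gen{x,u_i},\qquad F:=R_{i-1}\gen x . $$
The intersection $E\nabla K\cap E\nabla D$ is spanned by $(1,x,0)$.
If $\kappa\in B=K\cap D$, then $\nabla\kappa$ is a multiple of this
vector and has coordinates in $K$. As $x\notin K$, it vanishes.
Hence $B=R_{i-1}$, and the bound in Theorem~\ref{AS} is $0+2-1=1$.

Let $z:=(u_i,h(u_i))$. Corollary~\ref{indep}, applied over $R$,
gives $\td(z/F)=2$. Therefore $\td(z/KF)\geq1$. Since
$u_i=a_i+b_ix\in KF$, the element $h(u_i)$ is transcendental over
$KF$. Finally, $h(u_1),\ldots,h(u_{i-1})$ belong to $F$. They are
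algebraically independent over $K$, by the induction hypothesis and
Corollary~\ref{indep} applied over $R_{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $R\gen b=R(b)^{\rc}$ for every finite tuple $b$
in every elementary extension. By compactness, every definable
function on $R^l$ then agrees with semialgebraic functions on the
pieces of a finite definable partition of $R^l$. Cell decomposition
and induction on $l$ show that all definable sets are
semialgebraic, contrary to the hypothesis.

So there is a shortest tuple $(c,u)$, with $u$ a single element,
such that $R\gen{c,u}\neq R(c,u)^{\rc}$. Let $k_0$ be its length.
If some definable unary function is not semialgebraic, the same
compactness argument gives $k_0=1$. By minimality,
$R\gen c=R(c)^{\rc}$. Hence there is a definable function $H$ of
$k_0$ variables such that $H(c,u)$ is transcendental over
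$R\gen c(u)$.

Fix $k\geq k_0$, $r\geq1$ and $q>(r+1)(k+2)$. Lemma~\ref{many},
applied over $R\gen c$, provides an elementary extension $R'$ and
tuples $a,b$ in $R'$ such that the functions
$$ f_i(t):=H(c,a_i+b_it),\qquad i=1,\ldots,q, $$
are algebraically independent in $R'$. Write the formula of
Theorem~\ref{explicit}, part 2), for these functions with $r$
quantifiers, and regard $a,b,c$ as further free variables. It is an
$\cL_k$-formula over $R$, and defines a set $Y$ of existential rank
$\leq r$.

An existential $\cL_k$-definition of $Y$ with fewer quantifiers
would remain valid in $R'$. Substituting the parameters $a,b,c$
into it, we would contradict Theorem~\ref{explicit} for $R'$. Thus
the rank of $Y$ is exactly $r$.

The last assertion follows from the case $r=1$ and the
Tarski--Seidenberg theorem.
\end{proof}

\begin{remark}
If $R$ is not semialgebraic, then for every $k$ some definable
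function is not given piecewise by finitely many $\cL_k$-terms.
Otherwise, cell decomposition and induction on the number of
variables would yield quantifier elimination in $\cL_k$. In
particular, in a non-semialgebraic quasianalytic structure, neither
the quantifier elimination nor the description of functions by
terms from~\cite{Now2,RS} survives a bound on the number of
variables. This is so even if the structure is generated by one
function, and even though $\cL_k$ contains $1/x$ and all the roots.
\end{remark}

\begin{remark}
In part 1) of Theorem~\ref{explicit}, one cannot replace $\cL_k$ by
$\cL_{k+1}$. In $\matR_{\exp}$, let $f_j(t)=t^{\alpha_j}$ and
$g_j(t)=t^{\beta_j}$ for $t>0$, extended by zero, with exponents
linearly independent over $\mathbb Q$. The substitution
$t=|a_1|^{1/(\alpha_0-\alpha_1)}\tau$, or $t=\tau$ when $a_1=0$,
reduces the first equation to one with $k+1$ real parameters. Its
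positive roots are therefore given by finitely many
$\cL_{k+1}$-terms, which can be inserted into the second equation.
\end{remark}

\begin{remark}
Two questions are not settled here. Definable subsets of $R^{k+1}$
are quantifier-free in $\cL_k$, while our smallest example lies in
$R^{k+3}$; we do not know whether the hypothesis of
Theorem~\ref{explicit} always yields one in $R^{k+2}$. Also, our
lower bound on the number of quantifiers concerns existential
formulas, and we do not know whether it extends to formulas with
alternating quantifiers.
\end{remark}

\end{document}
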